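\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\ff}{\mathfrak f}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\sss}{\mathsf s}

\title[Boundary driven Ising lattice gas]{Hydrostatics and hydrodynamics of the boundary driven Ising lattice gas at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the hydrodynamic limit, the hydrostatic limit and Fick's law for the boundary driven Kawasaki dynamics of the Ising model, in any dimension and at any temperature. The conductivity is given by the Green--Kubo formula, and in the presence of a phase transition the limit is a Stefan problem.
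\end{abstract}

\maketitle

\section{Introduction}

The macroscopic description of a lattice gas held between particle reservoirs begins with a law of large numbers: the density follows a diffusion equation, and the stationary current obeys Fick's law. The static large deviations of Bodineau and Giacomin \cite{BG} and of Farfan \cite{Fa} measure the departures from this law and rely on it. These works concern gradient models with product equilibrium measures. The standard conservative model of statistical mechanics, the Kawasaki dynamics of the Ising model, is nongradient, and in dimension $d\ge2$ it has a phase transition. Each of these two difficulties has been overcome in the absence of the other.

For gradient models, Fick's law was proved by Eyink, Lebowitz and Spohn \cite{ELS} in dimension one and by Farfan, Landim and Mourragui \cite{FLM} in any dimension. Rezakhanlou \cite{Re} obtained the hydrodynamic limit of a gradient system with phase transitions.

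For nongradient models with product measures, Varadhan's method \cite{Va} was applied to exclusion processes in \cite{FUY} and to a one dimensional stationary state in \cite{KLO}, and the theory was made quantitative in \cite{FGW}. The result closest to ours is due to Varadhan and Yau \cite{VY}. They proved the hydrodynamic limit for Gibbs measures under a mixing condition imposed at all chemical potentials, which excludes a phase transition. Without mixing, Spohn and Yau \cite{SY} bounded the Green--Kubo coefficient, and the stationary problem with phase coexistence was studied at the mean field level in \cite{DPT}.

The goal of this article is to remove the restriction on the temperature. For arbitrary initial data we derive the hydrodynamic equation, whose diffusion coefficient vanishes on the coexistence interval. In the stationary state we obtain local equilibrium, Fick's law and the position of the interface between the two phases. To our knowledge, no such result was available for a nongradient dynamics below its critical temperature.

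There are two obstacles. First, the nongradient method rests on a description of the closed forms, whose proof uses a spectral gap of order $\ell^{-2}$ for the conservative dynamics in a cube of side $\ell$. At low temperature this gap can be exponentially small \cite{CCM}. Second, no description of the closed forms is available at the coexistence point, although the density may lie in the coexistence interval on a set of positive volume.

To deal with the first obstacle we use no conservative spectral gap. A random set of sites with exactly independent spins serves as a particle reservoir. It turns a closed form into a function to which a Poincar\'e inequality for the Glauber dynamics, at one chemical potential, can be applied. We then localize this function by conditioning on a randomly growing set, a step which requires no mixing at all. For the second obstacle we show that the single phase region accounts for all the entropy production. No current can then flow in the coexistence region.

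Several ingredients have precedents. The independent sites are a Bernoulli decomposition, as in \cite{AGKW}, and an estimate like Lemma \ref{move} is in \cite{SY}. Caccioppoli inequalities based on conditional expectations appear in \cite{GGM,FGW}, and revealing spins in random order is the idea of the pinning lemma \cite{Mo}. Lemma \ref{entropy} is in the spirit of \cite{Ko}, and the comparison of entropy productions in that of the gradient flow approach \cite{FS}.

We do not prove a large deviation principle. It would involve a mobility inside the coexistence interval, which we do not identify.

\section{Notation and Results}

\subsection{Boundary driven Kawasaki dynamics}

Fix $d\ge1$ and $\beta\ge0$, and let $X=\{0,1\}^{\bb Z^d}$. The configuration $\eta^{xy}$ has the spins at $x$ and $y$ exchanged, and $\eta^x$ has the spin at $x$ flipped. We write
$$
\nabla_{xy}g(\eta)=g(\eta^{xy})-g(\eta),\qquad D_xg(\eta)=g(\eta^x)-g(\eta).
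$$
Translations are denoted by $\tau_x$, nearest neighbor bonds by $b$, the number of particles in $\Lambda$ by $n_\Lambda$, and $\Lambda_\ell=[-\ell,\ell]^d\cap\bb Z^d$. Set
$$
H(\eta)=-\beta\sum_{b=\{x,y\}}\eta_x\eta_y,\qquad h_x(\eta)=\beta\sum_{|y-x|=1}\eta_y,\qquad p(s)=\frac1{1+e^{-s}} .
$$
The exchange rates $c_b:X\to(0,\infty)$ are local functions. They are covariant under the isometries of $\bb Z^d$ and satisfy detailed balance, $c_b(\eta^b)=c_b(\eta)e^{\nabla_bH(\eta)}$. The Metropolis rates are an example.

Let $\Omega=(0,1)\times\bb T^{d-1}$, with boundary $\Gamma$. Let $\Omega_N=\{0,\dots,N\}\times(\bb Z/N\bb Z)^{d-1}$ and $\Gamma_N=\{x\in\Omega_N:x_1\in\{0,N\}\}$. An element of $X_N=\{0,1\}^{\Omega_N}$ is regarded as an element of $X$, periodic in the last $d-1$ directions and empty outside the slab. Fix a smooth function $\theta:\overline\Omega\to\bb R$, whose restriction to $\Gamma$ is the chemical potential of the reservoirs. The process has generator
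$$
\mc L_Ng=N^2\sum_{b\subset\Omega_N}c_b\nabla_bg+N^2\sum_{x\in\Gamma_N}\big|\eta_x-p(\theta(x/N)+h_x)\big|\,D_xg .
$$
It is irreducible, and we denote its stationary measure by $\mu^N_{ss}$. The empirical measure $\pi^N=N^{-d}\sum_x\eta_x\delta_{x/N}$ belongs to the compact space $\mc M$ of positive measures on $\overline\Omega$ of mass at most $2$.

\subsection{Thermodynamics and conductivity}

A Gibbs measure with chemical potential $\lambda\in\bb R$ is a probability on $X$ under which each $\eta_x$, given the other spins, has mean $p(\lambda+h_x)$. For $\lambda=-\infty$ and $\lambda=+\infty$ we mean the Dirac masses at the empty and the full configuration. This is the ferromagnetic Ising model with external field $(\lambda-\lambda_c)/2$, where $\lambda_c=-d\beta$.

We use the following classical facts \cite{Ru}. Let $\mu_Q$ be the probability proportional to $e^{-H}$ on a cube $Q$ with empty exterior. The pressure $\pp(\lambda)=\lim|Q|^{-1}\log\mu_Q(e^{\lambda n_Q})$ is strictly convex. Its Legendre transform $\ff$ is continuous on $[0,1]$ and $\mc C^1$ on $(0,1)$, with $\ff'(0)=-\infty$ and $\ff'(1)=+\infty$. As $Q$ grows,
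\begin{equation}\label{ens}
\max_{0\le n\le|Q|}\Big|\frac1{|Q|}\log\mu_Q(n_Q=n)+\ff(n/|Q|)\Big|\to0 .
\end{equation}
The density $r$ of a translation invariant Gibbs measure satisfies $\ff'(r)=\lambda$. For $\lambda\ne\lambda_c$ there is only one Gibbs measure $\mu_\lambda$, and it is mixing under translations. The coexistence interval $\{r:\ff'(r)=\lambda_c\}$ has positive length when $d\ge2$ and $\beta$ is supercritical.

For $\lambda\neq\lambda_c$ the conductivity is defined by the variational form of the Green--Kubo formula,
\begin{equation}\label{GK}
\sigma(\lambda)|\xi|^2=\frac12\inf_F\sum_{i=1}^d\mu_\lambda\Big(c_{0,e_i}\Big[\xi_i(\eta_0-\eta_{e_i})+\nabla_{0,e_i}\sum_z\tau_zF\Big]^2\Big),\qquad\xi\in\bb R^d,
\end{equation}
where $F$ ranges over local functions. The quadratic form on the right is scalar by lattice symmetry. The function $\sigma$ is upper semicontinuous off $\lambda_c$, and $F=0$ gives $\sigma\le Cp(1-p)$. We shall see in Theorem \ref{closed} that $\sigma>0$. Put
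$$
\Phi(\lambda)=\int_{-\infty}^\lambda\sigma(s)\,ds,\qquad\varphi(r)=\Phi(\ff'(r)).
$$
Then $\varphi$ is continuous and nondecreasing on $[0,1]$, and it is constant on the coexistence interval.

\subsection{Hydrodynamics and hydrostatics}

Fix $T>0$. A measurable function $\rho:[0,T]\times\Omega\to[0,1]$ is a weak solution of
\begin{equation}\label{pde}
\partial_t\rho=\Delta\varphi(\rho),\qquad\varphi(\rho)|_\Gamma=\Phi(\theta),\qquad\rho(0,\cdot)=\rho_0,
\end{equation}
if $\varphi(\rho)-\Phi(\theta)\in L^2([0,T],H^1_0(\Omega))$ and, for all $G\in H^1_0(\Omega)$ and $t\le T$,
$$
\int_\Omega(\rho_t-\rho_0)G\,du=-\int_0^t\!\!\int_\Omega\nabla\varphi(\rho_s)\cdot\nabla G\,du\,ds .
$$
The two main results hold for all $d\ge1$ and all $\beta\ge0$.

\begin{theorem}\label{hydro}
Let $\rho_0:\Omega\to[0,1]$ be measurable. Problem \eqref{pde} has a unique weak solution $\rho$. For any initial distributions such that $\pi^N_0\to\rho_0(u)du$ in probability, $\pi^N_t\to\rho_t(u)du$ in probability for every $t\le T$.
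\end{theorem}

\begin{theorem}\label{static}
Assume that $\theta$ is not identically $\lambda_c$ on $\Gamma$. Let $w$ be the harmonic function with boundary values $\Phi(\theta)$, and let $\bar\lambda=\Phi^{-1}(w)$. Then $\bar\lambda\ne\lambda_c$ almost everywhere. For all $G\in\mc C(\overline\Omega)$ and all local functions $g$,
$$
\frac1{N^d}\sum_xG(x/N)\,\tau_xg\;\to\;\int_\Omega G(u)\,\mu_{\bar\lambda(u)}(g)\,du
$$
in $\mu^N_{ss}$-probability. Moreover, for $1\le i\le d$,
$$
\frac1{N^{d-1}}\sum_{x:\;x,\,x+e_i\in\Omega_N}G(x/N)\,\mu^N_{ss}\big(c_{x,x+e_i}(\eta_x-\eta_{x+e_i})\big)\;\to\;-\int_\Omega G\,\partial_iw\,du .
$$
\end{theorem}

For example, let $\theta$ take the constant values $\theta_0>\lambda_c>\theta_1$ on the left and right faces. The rescaled stationary current tends to $\int_{\theta_1}^{\theta_0}\sigma$, and the limiting density jumps across the whole coexistence interval on the plane
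$$
u_1=\int_{\lambda_c}^{\theta_0}\sigma\Big/\int_{\theta_1}^{\theta_0}\sigma .
$$

\section{The Gibbs Measures}

This section collects the estimates on Gibbs measures needed later. In the first two subsections, $\mu$ is any Gibbs measure with finite chemical potential $\lambda$, on $\bb Z^d$ or on $\Omega_N$, and $\|\cdot\|_2$ is the norm of $L^2(\mu)$. Changing a bounded number of spins multiplies the weight of a configuration by a bounded factor. If the number of particles is preserved, the bound does not depend on $\lambda$. We refer to this as finite energy.

\subsection{Free sites}

Let $A$ be a set of sites no two of which are neighbors. Given $\eta$, let $Z\subset A$ contain each $x\in A$ independently with probability
$$
q_x(\eta)=\tfrac12e^{-\eta_xh_x(\eta)}\in[\delta,\tfrac12],\qquad\delta=\tfrac12e^{-2d\beta}.
$$
The sites of $Z$ are called free, and $E$ denotes expectation for the pair $(\eta,Z)$.

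\begin{lemma}\label{free}
Given $Z$ and the spins outside $Z$, the spins in $Z$ are independent with mean $p(\lambda)$.
\end{lemma}

\begin{proof}
For $x\in A$, the field $h_x$ depends only on spins outside $A$. The conditional weight of a free spin, given everything else, is thus $e^{(\lambda+h_x)\eta_x}q_x=\frac12e^{\lambda\eta_x}$.
\end{proof}

\subsection{Moving particles}

A cocycle is a measurable function $\omega(\eta,\eta')$, defined when $\eta'$ is obtained from $\eta$ by permuting finitely many sites, such that $\omega(\eta,\eta'')=\omega(\eta,\eta')+\omega(\eta',\eta'')$ almost surely. An example is $g(\eta')-g(\eta)$. We write $\omega_{xy}(\eta)=\omega(\eta,\eta^{xy})$. The identity $(xy)=(xz)(zy)(xz)$ and finite energy give
\begin{equation}\label{tri}
\|\omega_{xy}\|_2\le C\big(\|\omega_{xz}\|_2+\|\omega_{zy}\|_2\big).
\end{equation}

\begin{lemma}\label{move}
There is $C=C(d,\beta)$ such that, for every cocycle and $y=x+ne_i$,
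$$
\|\omega_{xy}\|_2^2\le Cn\sum_{b\subset[x,y]}\|\omega_b\|_2^2 .
$$
On $\Omega_N$ we assume that $n\le N/2$.
\end{lemma}

\begin{proof}
We first prove the bound with $n^3$ in place of $n$. By antisymmetry and finite energy it suffices to consider $\eta_x=1$, $\eta_y=0$. Let $x=x_1<\dots<x_k$ be the occupied sites of the segment, and let $x_{k+1}=y$. Slide the particle at $x_k$ to $x_{k+1}$, then the particle at $x_{k-1}$ to $x_k$, and so on. This leads to $\eta^{xy}$ and uses each bond once. The configuration seen when $b$ is used differs from $\eta$ at no more than four sites. It determines $\eta$ once the two ends of the current slide are given, and there are at most $(n+1)^2$ choices for them. Schwarz inequality and finite energy give the claim.

By \eqref{tri} we may now assume that $n$ is even. Take $A=\{x,x+2e_i,\dots,y\}$. Given $\eta$, both $x$ and $y$ are free with probability at least $\delta^2$. In that case $(xy)$ is a product of at most $n$ transpositions of consecutive free sites, each used at most twice. By Lemma \ref{free} these preserve the law of $(\eta,Z)$. Given $\eta$, two sites $z<z'$ of $A$ are consecutive free sites with probability at most $(1-\delta)^{|z'-z|/2-1}$. Hence
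$$
\|\omega_{xy}\|_2^2\le Cn\sum_{z<z'}(1-\delta)^{|z'-z|/2}\|\omega_{zz'}\|_2^2 ,
$$
and it remains to insert the first bound.
\end{proof}

\subsection{An interior Poincar\'e inequality}

In the heat bath dynamics each spin is resampled at rate one from its conditional law. We run it from all initial configurations with the same clocks and the same uniform variables. The following known result is the only quantitative mixing property that we use.

\begin{proposition}\label{WM}
Let $\lambda\neq\lambda_c$ be finite. There are $C,\gamma>0$ with the following properties.

{\rm(i)} The expectations of $\eta_0$ in $\Lambda_\ell$ with full and with empty boundary conditions differ by at most $Ce^{-\gamma\ell}$.

{\rm(ii)} For the heat bath dynamics on $\bb Z^d$, any two initial configurations give different spins at the origin at time $t$ with probability at most $Ce^{-\gamma t}$.
\end{proposition}

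Part (i) is weak mixing in a nonzero field, proved in \cite{SS} for $d=2$ and in \cite{Ott} for all $d$. That (i) implies (ii) for ferromagnets is a theorem of Martinelli and Olivieri \cite{MO}. By (i) and monotonicity, covariances decay exponentially, so that
\begin{equation}\label{var}
{\rm Var}_{\mu_\lambda}(n_{\Lambda_\ell})\le C\ell^d .
\end{equation}

\begin{lemma}\label{poinc}
Let $\lambda\ne\lambda_c$ be finite. There are $C$ and $\ve_\ell\to0$ with the following property. Consider the Gibbs measure in $\Lambda_{4\ell}$ with any boundary condition, and let $E'$ be the conditional expectation given the spins outside $\Lambda_{2\ell}$. For every complex function $v$,
$$
\|v-E'v\|_2^2\le C\sum_{x\in\Lambda_{4\ell}}\|D_xv\|_2^2+\ve_\ell\|v\|_2^2 .
$$
\end{lemma}

\begin{proof}
Let $P_t=e^{-tS}$ be the heat bath semigroup in $\Lambda_{4\ell}$. Take $t=c\ell$, with $c$ so small that the probability of a chain of $\ell$ successive neighboring updates before time $t$ is at most $C\ell^de^{-\gamma t}$. Start from two configurations $\eta,\eta'$ which agree outside $\Lambda_{2\ell}$. In the absence of such a chain, at time $t$ they agree outside $\Lambda_{3\ell}$, while in $\Lambda_{3\ell}$ they coincide with the dynamics on $\bb Z^d$. By Proposition \ref{WM} they have coalesced, except with probability $\alpha\le C\ell^de^{-\gamma t}$. Schwarz inequality gives, for every function $g$,
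$$
|P_tg(\eta)-P_tg(\eta')|^2\le2\alpha\big(P_t|g|^2(\eta)+P_t|g|^2(\eta')\big).
$$
Averaging over conditionally independent $\eta,\eta'$ yields $\|(1-E')P_tg\|_2^2\le2\alpha\|g\|_2^2$.

Let $\Pi$ be the spectral projection of $S$ on $[0,\gamma/4]$. Then $\Pi v=P_tg$ with $\|g\|_2\le e^{\gamma t/4}\|v\|_2$, so that $\|(1-E')\Pi v\|_2^2\le C\ell^de^{-\gamma t/2}\|v\|_2^2$. On the other hand, $\|v-\Pi v\|_2^2\le(4/\gamma)\sum_x\|D_xv\|_2^2$.
\end{proof}

\section{The Closed Forms}

In this section we describe the closed forms at every noncritical chemical potential. Let $\mu$ be a translation invariant Gibbs measure on $\bb Z^d$. A closed form is a translation invariant cocycle with $\omega_b\in L^2(\mu)$. Closed forms make up a Hilbert space for
$$
\langle\omega,\omega'\rangle=\frac12\sum_{i=1}^d\mu\big(c_{0,e_i}\,\omega_{0,e_i}\,\omega'_{0,e_i}\big),
$$
with norm $\|\cdot\|$. It contains the linear forms $\hat\xi$, for $\xi\in\bb R^d$, and the exact forms $dF$, for $F$ local:
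$$
\hat\xi_{xy}=(\eta_x-\eta_y)\,\xi\cdot(y-x),\qquad(dF)_{xy}=\nabla_{xy}\sum_z\tau_zF .
$$

\subsection{The slope}

For $1\le i\le d$ take $A=2\bb Ze_i$, and let $z^+$ be the first free site after the origin. Define the slope $\kappa(\omega)\in\bb R^d$ by
\begin{equation}\label{slope}
\kappa_i(\omega)=\frac14E\big[\one_{0\in Z}(\eta_0-\eta_{z^+})\,\omega_{0z^+}\big]=\frac14\sum_{k\ge1}\mu\big(w_k\,(\eta_0-\eta_{2ke_i})\,\omega_{0,2ke_i}\big),
\end{equation}
where $w_k=q_0\,q_{2ke_i}\prod_{0<j<k}(1-q_{2je_i})\le(1-\delta)^k$. By Lemma \ref{move}, $|\kappa(\omega)|\le C\|\omega\|$, uniformly in $\lambda$. Kac's formula gives $E[\one_{0\in Z}|z^+|]=2$. Hence, by Lemma \ref{free},
\begin{equation}\label{lin}
\kappa(\hat\xi)=p(1-p)\,\xi,\qquad p=p(\lambda).
\end{equation}
For the rest of this section $\lambda\ne\lambda_c$ is finite and fixed, $\mu=\mu_\lambda$, and constants may depend on $\lambda$.

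\begin{lemma}\label{sub}
If $\kappa(\omega)=0$, then $\|\omega_{xy}\|_2=o(|x-y|)$ as $|x-y|\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{tri} it suffices to take $x=0$ and $y=ne_i$ with $n$ even. As in Lemma \ref{move}, we may restrict to the event $\{0,y\in Z\}$.

The variable $Y=\one_{0\in Z}\,\omega_{0z^+}$ is square integrable. Exchanging the spins at $0$ and $z^+$ preserves the law and changes the sign of $Y$. Thus $EY=0$ and $E[\eta_0Y]=2\kappa_i=0$, so that
\begin{equation}\label{cent}
E[Y\one_{\eta_0=s}]=0,\qquad s=0,1 .
\end{equation}
For free $z\ge0$, let $T_z$ carry the spin at $0$ to $z$ and move each free spin of $(0,z]$ back to the preceding free site. This map preserves the law on $\{0,z\in Z\}$, and
\begin{equation}\label{pass}
\omega(\eta,T_y\eta)=\sum_{z\in Z\cap[0,y)}(\tau_zY)(T_z\eta,Z).
\end{equation}
Choose a bounded local function $g$ of $(\eta,Z)$, vanishing when $0\notin Z$, with $E(Y-g)^2\le\ve^2$. Replacing $Y$ by $g$ changes \eqref{pass} by at most $n\ve$ in $L^2$.

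For $s=0,1$, let $g_s$ be $g$ evaluated after moving each free spin of $(-\infty,0]e_i$ back to the preceding free site and putting $s$ at the origin. This is a local function. For all but a bounded number of $z$ we have $(\tau_zg)(T_z\eta,Z)=\tau_zg_s$ with $s=\eta_0$. Lemma \ref{free} shows that $Eg_s=E[g\one_{\eta_0=s}]/(p^s(1-p)^{1-s})$, which is $O(\ve)$ by \eqref{cent}. The pair $(\eta,Z)$ is ergodic under $\tau_{2e_i}$, since $\mu$ is mixing. By the ergodic theorem, \eqref{pass} has norm at most $C\ve n+o(n)$, and hence $o(n)$.

Finally, let $y^-$ be the last free site before $y$. Since $T_y\eta=T_{y^-}\eta^{0y}$,
$$
\omega_{0y}(\eta)=\omega(\eta,T_y\eta)-\omega(\eta^{0y},T_{y^-}\eta^{0y}).
$$
The last term has the law of \eqref{pass} without its final summand, and that summand is bounded in $L^2$.
\end{proof}

It follows that $\kappa(dF)=0$. Indeed, by \eqref{lin} we can choose $\xi$ with $\kappa(dF-\hat\xi)=0$. Since $(dF)_{xy}$ is bounded, the lemma forces $\xi=0$.

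\subsection{Bounded potentials}

The next result replaces the spectral gap of the conservative dynamics.

\begin{lemma}\label{pot}
Assume that $\kappa(\omega)=0$. For every $\ve>0$ and all large $\ell$ there is a function $U$ on $X$ such that
$$
|U|\le\ve\,\ell^{1+d/2},\qquad\|\nabla_bU-\omega_b\|_2\le\ve\quad\text{for all }b\subset\Lambda_{2\ell}.
$$
\end{lemma}

\begin{proof}
Fix an integer $m\ge8$. The constants $C,c$ below do not depend on $m$, and $o(1)$ refers to $\ell\to\infty$ with $m$ and $\ve$ fixed. Let
$$
\Lambda=\Lambda_{4\ell},\qquad A=(2\bb Z)^d\cap(\Lambda_{m\ell}\setminus\Lambda_{4\ell+1}),\qquad M=|Z|.
$$
Let $\mc G$ be generated by $Z$ and the spins outside $\Lambda\cup Z$. Given $\mc G$, the configurations $\eta_\Lambda$ and $\eta_Z$ are independent. The first is Gibbs in $\Lambda$, and the second is Bernoulli with density $p$. The event $\mc E=\{M\ge c(m\ell)^d\}$ belongs to $\mc G$ and has probability $1-o(1)$.

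\smallskip
\emph{The reservoir.} Condition on $\mc G$ and assume $\mc E$. For each value of the total number of particles in $\Lambda\cup Z$, integrate $\omega$ from a fixed base configuration. This gives a function $V(\eta_\Lambda,\eta_Z)$ whose increments under exchanges within $\Lambda\cup Z$ are given by $\omega$. Let $\hat V(\eta_\Lambda,k)$ be the average of $V$ over all $\eta_Z$ with $k$ particles. Put $s=n_\Lambda-\mu(n_\Lambda)$, and let $I$ be the set of integers within $\sqrt M$ of $Mp+\mu(n_\Lambda)$. For $|s|\le3\sqrt M$ define
$$
W(\eta_\Lambda)=\frac1{|I|}\sum_{n\in I}\hat V(\eta_\Lambda,n-n_\Lambda).
$$
The values $k=n-n_\Lambda$ which occur are within $4\sqrt M$ of $Mp$, where the binomial probabilities are at least $c/\sqrt M$. So $W$ is an average of $V$ over $\eta_Z$, for a probability whose density with respect to the Bernoulli law is at most $C$.

Let $\mc E'=\mc E\cap\{|s|\le2\sqrt M\}$. For $b\subset\Lambda_{2\ell}$, $\nabla_bW$ is the same average of $\omega_b$. Therefore
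\begin{equation}\label{W1}
E\big[\one_{\mc E'}|\nabla_bW-\omega_b|^2\big]\le C\,\|\omega_b-\mu(\omega_b|\eta_\Lambda)\|_2^2=o(1),
\end{equation}
uniformly in $b$, by martingale convergence and translation invariance.

Removing a uniformly chosen point from a uniform $k$-subset of $Z$ leaves a uniform $(k-1)$-subset. Hence, if $x\in\Lambda$ is empty, $\hat V(\eta_\Lambda^x,k-1)-\hat V(\eta_\Lambda,k)$ is the average of $k^{-1}\sum_{y\in Z}\eta_y\,\omega_{xy}$ over the $\eta_Z$ with $k$ particles. As $k\ge Mp/2\ge c|A|$, Lemma \ref{sub} gives
\begin{equation}\label{W2}
E\big[\one_{\mc E'}(1-\eta_x)|D_xW|^2\big]\le C\max_{y\in A}\|\omega_{xy}\|_2^2=o(\ell^2),
\end{equation}
uniformly in $x\in\Lambda$.

\smallskip
\emph{Exponentiation.} Let $\chi:\bb R\to[0,1]$ be $2$-Lipschitz, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ outside $[-1,1]$. With $B=\ve\ell^{1+d/2}$, set
$$
v=\one_{\mc E}\,\chi(s/\sqrt M)\,e^{iW/B},\qquad v'=E[v\,|\,\mc G,\eta_{\Lambda\setminus\Lambda_{2\ell}}].
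$$
By \eqref{W2} and finite energy, $\sum_{x\in\Lambda}E|D_xv|^2\le Cm^{-d}+o(1)$. By \eqref{var}, the probability that $|v|\ne1$ obeys the same bound. Lemma \ref{poinc}, applied given $\mc G$, then yields
\begin{equation}\label{near1}
E\,|v\,\overline{v'}-1|^2\le Cm^{-d}+o(1).
\end{equation}

Let $\tilde U=B\,{\rm Im}(v\overline{v'})$, so that $|\tilde U|\le B$. An exchange across $b\subset\Lambda_{2\ell}$ changes neither $s$ nor $v'$. Thus
$$
\nabla_b\tilde U=B\,{\rm Im}\big(v\overline{v'}\,(e^{i\nabla_bW/B}-1)\big).
$$
By \eqref{W1} we may replace $\nabla_bW$ by $\omega_b$ here, at a cost $o(1)$ in $L^2$. Since $B\to\infty$, dominated convergence gives $\nabla_b\tilde U=\omega_b\,{\rm Re}(v\overline{v'})+o(1)$ in $L^2$, uniformly in $b$. The variables $\omega_b^2$ have at most $d$ different laws, so they are uniformly integrable. By \eqref{near1}, $E|\nabla_b\tilde U-\omega_b|^2\le\ve^2$ if first $m$ and then $\ell$ are large.

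Take $U=E[\tilde U|\eta]$. The law of $Z$ given $\eta$ does not depend on $\eta_\Lambda$, so this expectation commutes with $\nabla_b$.
\end{proof}

\subsection{The decomposition}

\begin{theorem}\label{closed}
Let $\lambda\ne\lambda_c$ be finite and let $\omega$ be a closed form for $\mu_\lambda$. Put $\xi=\kappa(\omega)/(p(1-p))$. Then $\omega-\hat\xi$ is a limit of exact forms. If $\omega$ is orthogonal to the exact forms, then
\begin{equation}\label{harm}
\|\omega\|^2=\sigma(\lambda)|\xi|^2,\qquad\langle\omega,\hat\xi'\rangle=\sigma(\lambda)\,\xi\cdot\xi'\quad\text{for all }\xi'\in\bb R^d.
\end{equation}
Moreover, $\sigma(\lambda)>0$.
\end{theorem}

\begin{proof}
The slope is continuous and vanishes on exact forms. For the first assertion it is therefore enough to show that $\omega=0$ whenever $\kappa(\omega)=0$ and $\omega$ is orthogonal to the exact forms. By translation invariance, orthogonality means that
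\begin{equation}\label{orth}
\sum_b\mu(c_b\,\omega_b\nabla_bF)=0\qquad\text{for every local }F.
\end{equation}
Take $U$ from Lemma \ref{pot}. For finite $S$ let $F_S=\mu(U|\eta_S)$. Let $N_b$ be the set of sites within a fixed distance of $b$, large enough to contain the neighbors of $b$ and the sites on which $c_b$ depends. If $N_b\subset S$, the Markov property gives $\nabla_bF_S=\mu(\nabla_bU|\eta_S)$.

Let $\partial S$ be the set of bonds such that $N_b$ meets both $S$ and its complement, and put $\Delta_b(S)=\|F_{S\cup N_b}-F_S\|_2$. Call $S$ admissible if $\Lambda_\ell\subset S\subset\Lambda_{2\ell}$ and $N_b\subset\Lambda_{2\ell}$ for all $b\in\partial S$. We apply \eqref{orth} to $F_S$ with $S$ admissible.

A bond with $N_b\subset S$ contributes $\mu(c_b\,\mu(\omega_b|\eta_S)^2)+O(\ve\|\omega\|)$. The first term is nonnegative. For $b\subset\Lambda_{\ell/2}$ and $\ell$ large it is at least $\frac12\mu(c_b\omega_b^2)$, by martingale convergence. For $b\in\partial S$, finite energy gives
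$$
\|\nabla_bF_S\|_2\le\|\nabla_bF_{S\cup N_b}\|_2+C\Delta_b(S)\le C\big(\|\omega\|+\ve+\Delta_b(S)\big).
$$
The other bonds do not contribute. If $\omega\neq0$, we obtain
\begin{equation}\label{cacc}
\ell^d\big(c\|\omega\|-C\ve\big)\le C\sum_{b\in\partial S}\big(\|\omega\|+\ve+\Delta_b(S)\big).
\end{equation}

We average this inequality along a growth process. Let $S_0=\Lambda_\ell$ and, for each $b\in\partial S_t$, let $S_t$ jump to $S_t\cup N_b$ at rate one. Let $t_*$ be the first time at which $S_t$ is not admissible, and denote expectation by $\bb E$. Each jump adds at least one site, and increases $\|F_S\|_2^2$ by $\Delta_b(S)^2$. By Dynkin's formula,
$$
\bb E\int_0^{t_*}|\partial S_t|\,dt\le C\ell^d,\qquad\bb E\int_0^{t_*}\sum_{b\in\partial S_t}\Delta_b(S_t)^2\,dt\le\|U\|_2^2\le\ve^2\ell^{d+2}.
$$
If $t_*\le t$, there is a chain of $k=\lfloor c\ell\rfloor$ bonds, with successive neighborhoods overlapping, whose clocks ring in order before time $t$. This has probability at most $C\ell^d(Ct)^k/k!$. Hence $\bb Et_*\ge c\ell$.

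Integrate \eqref{cacc} up to $t_*$, take expectations and use Schwarz inequality. For $\ve$ small we get
$$
c\,\ell^{d+1}\big(c\|\omega\|-C\ve\big)\le C(\|\omega\|+\ve)\ell^d+C\ve\,\ell^{d+1}.
$$
Letting $\ell\to\infty$ and then $\ve\to0$ contradicts $\omega\ne0$. This proves the first assertion.

A closed form orthogonal to the exact forms is thus the projection of $\hat\xi$ on their orthogonal complement, and \eqref{harm} follows from \eqref{GK}. Finally, $p(1-p)|\xi|=|\kappa(\hat\xi+dF)|\le C\|\hat\xi+dF\|$ for all $F$, so that $\sigma>0$.
\end{proof}

\section{The Limit Points}

We now turn to the dynamics, started from arbitrary distributions, and study its limit points. Let $\mu^N$ be the probability on $X_N$ proportional to $e^{-H}$, and let $\nu_t=f_t\mu^N$ be the law at time $t$. Constants no longer depend on the chemical potential. Subsequences are extracted without further mention.

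\subsection{Entropy production}

Let $B_N=\sum_x\theta(x/N)\eta_x$ and $\mc H_N(t)=\mu^N(f_t\log f_t)-\nu_t(B_N)$, so that $|\mc H_N|\le CN^d$. Put
$$
I_x^\lambda(f)=\mu^N\Big(e^{\lambda n}\big(D_x\sqrt{fe^{-\lambda n}}\big)^2\Big),\qquad n=n_{\Omega_N}.
$$
Exchanges are reversible for $\mu^N$, and boundary flips are reversible for $e^{B_N}\mu^N$. Hence
\begin{equation}\label{bal}
\dot{\mc H}_N\le-\frac{N^2}2\sum_b\mu^N\big(c_b\nabla_bf_t\,\nabla_b(\log f_t-B_N)\big)-cN^2\sum_{x\in\Gamma_N}I_x^{\theta(x/N)}(f_t).
\end{equation}
Since $|\nabla_bB_N|\le C/N$, Young's inequality gives
\begin{equation}\label{dir}
\int_0^T\Big\{\sum_b\mu^N\big((\nabla_b\sqrt{f_t})^2\big)+\sum_{x\in\Gamma_N}I_x^{\theta(x/N)}(f_t)\Big\}dt\le CN^{d-2}.
\end{equation}
If a function $W$ is not changed by boundary flips, then
\begin{equation}\label{kol}
\frac d{dt}\nu_t(W)=-\frac{N^2}2\sum_b\mu^N(c_b\nabla_bf_t\,\nabla_bW).
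\end{equation}

A cylinder function on $\mc M$ is a smooth function of the integrals of finitely many eigenfunctions of the Dirichlet Laplacian. Boundary flips do not change such a function $\Psi(\pi^N)$, and an exchange across a bond changes it by $O(N^{-d-1})$. By \eqref{dir} and \eqref{kol}, the maps $t\mapsto\nu_t(\Psi(\pi^N))$ are equicontinuous. So the law of $\pi^N_t$ converges, for every $t$, to a law $\mc P_t$ which is continuous in $t$ and carried by densities $\rho:\Omega\to[0,1]$.

\subsection{Local equilibrium}

Let $\bb M_N$ be the image of $dt\,\nu_t(d\eta)\,N^{-d}\sum_x$ under the map to $(t,\pi^N,x/N,\tau_x\eta)$. These measures live on a compact space, and their limit can be written as
$$
\bb M=\bb Q(d\zeta)\,\mu_\zeta(d\eta),\qquad\zeta=(t,\rho,u),\qquad\bb Q=dt\,\mc P_t(d\rho)\,du .
$$
For almost every $\zeta$, the measure $\mu_\zeta$ is translation invariant with density $\rho(u)$. We write $\lambda=\lambda_\zeta=\ff'(\rho(u))$.

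\begin{lemma}\label{LE}
For almost every $\zeta$, $\mu_\zeta$ is a Gibbs measure with chemical potential $\lambda_\zeta$. Moreover,
\begin{equation}\label{trace}
\lim_{\ve\to0}\frac1\ve\int_{{\rm dist}(u,\Gamma)<\ve}|p(\lambda_\zeta)-p(\theta(u))|\,d\bb Q=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $a_x=\eta_xe^{-h_x}$ and $a'_x=1-\eta_x$. For the first assertion, enlarge $\zeta$ by the empirical measures of $a$ and $a'$. Their limiting densities $\alpha(u),\alpha'(u)$ satisfy $\alpha+\alpha'\ge e^{-2d\beta}$. Let $G$ be a continuous function of the enlarged variable, compactly supported in $u$. Let $g$ be a local function which does not depend on $\eta_0$. For $y$ far from $x$, the exchange $\eta\mapsto\eta^{xy}$ maps $e^{-H}a_xa'_y$ to $e^{-H}a_x'a_y$, and it changes $G$ by $o(1)$. Hence
$$
\big|\nu_t\big(G\,\tau_xg\,(a_xa'_y-a'_xa_y)\big)\big|\le C\|\nabla_{xy}\sqrt{f_t}\|_2+o(1),
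$$
the norm being that of $L^2(\mu^N)$. Average over $t$, $x$ and $y\in x+\Lambda_{\ve N}$. By \eqref{tri}, Lemma \ref{move} and \eqref{dir}, the average of the right side is at most $C\ve+o(1)$. Letting $N\to\infty$ and then $\ve\to0$, we find that almost surely
$$
\alpha'(u)\,\mu_\zeta(g\,a_0)=\alpha(u)\,\mu_\zeta(g\,a'_0)\qquad\text{for all such }g .
$$
Together with translation invariance, this says that $\mu_\zeta$ is Gibbs with chemical potential $\log(\alpha/\alpha')\in[-\infty,\infty]$. Its density is $\rho(u)$, so this potential equals $\ff'(\rho(u))$. Averaging over the additional variables preserves the Gibbs property.

Now let $x$ be within distance $\ve N$ of $\Gamma_N$. Let $\bar x$ be the nearest boundary site, and let $\bar\theta=\theta(\bar x/N)$. A flip at $x$ is a flip at $\bar x$ combined with the exchange of $x$ and $\bar x$, in an order depending on the two spins. Thus, for continuous $G$ with $|G|\le1$,
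$$
\big|\nu_t\big(G\,(a_x-e^{\bar\theta}a'_x)\big)\big|\le CI_x^{\bar\theta}(f_t)^{1/2}+o(1)\le CI_{\bar x}^{\bar\theta}(f_t)^{1/2}+C\|\nabla_{x\bar x}\sqrt{f_t}\|_2+o(1).
$$
The average of the right side over $t$ and these $x$ is at most $C\sqrt\ve+o(1)$, by Lemma \ref{move} and \eqref{dir}. Since $\mu_\zeta(a_0)=p(\lambda)\,\mu_\zeta(a_0+a'_0)$, we have $|p(\lambda)-p(\bar\theta)|\le C|\mu_\zeta(a_0-e^{\bar\theta}a_0')|$. Letting $N\to\infty$ and taking the supremum over $G$ gives \eqref{trace}.
\end{proof}

\subsection{The current}

Let $\sss$ be a permutation of finitely many sites and $\sss_x$ its translate by $x$. For a function $G$ of $(\zeta,\eta)$ set
$$
J^N_\sss(G)=N^{1-d}\sum_x\int_0^T\mu^N\big(G(t,\pi^N,x/N,\tau_x\eta)\,[f_t(\sss_x\eta)-f_t(\eta)]\big)\,dt,
$$
where the sum runs over those $x$ for which $\sss_x$ acts inside $\Omega_N$. Write the bracket as a difference of squares. By \eqref{dir} and finite energy, $|J^N_\sss(G)|\le C_\sss\sup|G|$. For continuous $G$ we also get $\limsup_N|J_\sss^N(G)|\le C_\sss\|G\|_{L^2(\bb M)}$. In the same way, $O(N^{d-1})$ sites $x$ make no contribution to the limit. Hence there are $\omega_\sss\in L^2(\bb M)$ such that
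\begin{equation}\label{Jlim}
J^N_\sss(G)\to\int G\,\omega_\sss\,d\bb M\qquad\text{for all continuous }G .
\end{equation}

Translating $x$, or permuting finitely many spins in the argument $\pi^N$, changes $G$ by $o(1)$ uniformly. So the $\omega_\sss$ are translation covariant. They vanish on $\{\sss\eta=\eta\}$. They also satisfy $\omega_{\sss'\sss}(\eta)=\omega_\sss(\eta)+\omega_{\sss'}(\sss\eta)$. To see this, split the increment of $f_t$ in two and change variables in one term: the local factor $e^{H-H\circ\sss^{-1}}$ which appears is the same for $\mu^N$ and for $\mu_\zeta$.

Thus, for almost every $\zeta$, we have a closed form $\omega$ for $\mu_\zeta$. It vanishes when $\lambda=\pm\infty$. Define the current $j\in L^2(\bb Q;\bb R^d)$ by
$$
j\cdot\xi=-\langle\omega,\hat\xi\rangle .
$$
Let $\Psi$ be a cylinder function, with gradient $\Psi'(\rho)\in H^1_0(\Omega)$. For $b=\{x,x+e_i\}$,
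$$
\nabla_b\Psi(\pi^N)=N^{-d-1}\big[(\eta_x-\eta_{x+e_i})\,\partial_i\Psi'(x/N)+o(1)\big].
$$
By \eqref{kol} and \eqref{Jlim}, in the sense of distributions in $t$,
\begin{equation}\label{liou}
\frac d{dt}\mc P_t(\Psi)=\mc P_t\Big(\int_\Omega j\cdot\nabla\Psi'\,du\Big).
\end{equation}
This extends to every $\Psi$ on $H^{-1}(\Omega)$ with a Lipschitz gradient $\Psi':H^{-1}\to H^1_0$. Indeed, compose $\Psi$ with the projection on finitely many eigenfunctions, mollify, and use dominated convergence.

\begin{lemma}\label{fick}
For almost every $(t,\rho)$, the function $p(\lambda)-p(\theta)$ belongs to $H^1_0(\Omega)$, and $\nabla p(\lambda)=\kappa(\omega)\in L^2(\bb Q)$. Almost everywhere on the set where $\lambda$ is finite and different from $\lambda_c$,
\begin{equation}\label{single}
j=-\sigma(\lambda)\nabla\lambda,\qquad\|\omega\|^2=-j\cdot\nabla\lambda,\qquad\text{where }\nabla\lambda=\frac{\nabla p(\lambda)}{p(\lambda)(1-p(\lambda))}.
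\end{equation}
\end{lemma}

\begin{proof}
Let $G(t,\pi,u)$ be a product of a cylinder function and a smooth function of $(t,u)$ with compact support in $(0,T)\times\Omega$. Let $\Theta(\eta)$ be the expectation, given $\eta$, of the spin at the first free site of $\{0,2e_i,4e_i,\dots\}$. This is a continuous function on $X$, and $\mu_\zeta(\Theta)=p(\lambda)$ by Lemma \ref{free}. From $\Theta=q_0\eta_0+(1-q_0)\tau_{2e_i}\Theta$ we get
\begin{equation}\label{thermo}
\Theta-\tau_{2e_i}\Theta=\sum_{k\ge1}w_k\,(\eta_0-\eta_{2ke_i}).
\end{equation}
Integrate both sides against $NG\,d\bb M_N$. After a summation by parts, the left side tends to $2\int p(\lambda)\,\partial_iG\,d\bb Q$.

On the right side, the terms with $k>\sqrt N$ are negligible. For the others, $e^{-H}w_k$ is invariant under the exchange $\sss$ of $0$ and $2ke_i$, and this exchange changes $NG$ by $O(kN^{-d})$. The $k$-th term is therefore
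$$
-\tfrac12J^N_\sss\big(G\,w_k(\eta_0-\eta_{2ke_i})\big)+O\big(k(1-\delta)^kN^{-d}\big).
$$
It is bounded by $Ck(1-\delta)^k$, by Lemma \ref{move} and \eqref{dir}. In view of \eqref{slope}, the right side tends to $-2\int G\,\kappa_i(\omega)\,d\bb Q$. This proves that $\nabla p(\lambda)=\kappa(\omega)$, and \eqref{trace} identifies the boundary values.

Next, let $F$ be local and apply \eqref{kol} to $W_t=N^{-d-1}\sum_xG(t,\pi^N,x/N)\,\tau_xF$. Both $W$ and $\partial_tW$ are $O(1/N)$. For a bond $b$ at $x$,
$$
\nabla_bW=N^{-d-1}\big[G(t,\pi^N,x/N)\,(dF)_b+O(1/N)\big].
$$
Integrating in time gives $\int G\,\langle\omega,dF\rangle\,d\bb Q=0$. So $\omega$ is almost surely orthogonal to the exact forms, and \eqref{single} follows from Theorem \ref{closed}.
\end{proof}

\subsection{The coexistence region}

It remains to show that $j=0$ where $\lambda=\lambda_c$. We compute the dissipation of the free energy
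$$
\mc F(\rho)=\int_\Omega\big(\ff(\rho)-\theta\rho\big)\,du
$$
in two ways, first from the particle system and then from \eqref{liou}.

\begin{lemma}\label{entropy}
For every continuous $\phi$, $\;N^{-d}\int_0^T\phi\,\mc H_N\,dt\to\int_0^T\phi\,\mc P_t(\mc F)\,dt$.
\end{lemma}

\begin{proof}
Write ${\rm Ent}$ for relative entropy. Cut $\Omega_N$ into cubes $Q$ of side $k$, leaving $O(kN^{d-1})$ sites. Up to an error $CN^d/k+O(kN^{d-1})$, the entropy $\mu^N(f_t\log f_t)$ equals that of $\nu_t$ with respect to $\prod_Q\mu_Q$. By the chain rule and convexity, the latter lies between
$$
\sum_Q{\rm Ent}(\nu_t|_Q\,|\,\mu_Q)\qquad\text{and}\qquad\sum_Q\nu_t\big({\rm Ent}(\nu_t(\cdot|\eta_{Q^c})\,|\,\mu_Q)\big).
$$
Let $s_Q$ be the expectation under $\nu_t$ of $-\log\mu_Q(n_Q=n)$ evaluated at $n=n_Q$. Keeping only the variable $n_Q$, each term on the left is at least $s_Q-\log(|Q|+1)$.

Each term on the right is at most $s_Q$ plus the mean entropy of $\nu_t(\cdot|\eta_{Q^c},n_Q)$ with respect to $\mu_Q(\cdot|n_Q)$. Replacing this reference measure by $\mu^N(\cdot|\eta_{Q^c},n_Q)$ costs $Ck^{d-1}$. The logarithmic Sobolev inequality on a finite set bounds what remains by $C_k\sum_{b\subset Q}\mu^N((\nabla_b\sqrt{f_t})^2)$, which is negligible by \eqref{dir}.

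Now use \eqref{ens}, average over the position of the partition, and let $N\to\infty$. Up to an error that vanishes as $k\to\infty$, we obtain $\int\phi\,\mu_\zeta(\ff(n_Q/|Q|))\,d\bb Q$. By the ergodic theorem, $n_Q/|Q|$ converges under $\mu_\zeta$ to the density of the ergodic component. This lies in the set $\{\ff'=\lambda_\zeta\}$, on which $\ff$ is affine. The limit is therefore $\int\phi\,\ff(\rho(u))\,d\bb Q$. The convergence of the term $\nu_t(B_N)$ is immediate.
\end{proof}

\begin{proposition}\label{current}
For almost every $(t,\rho)$, $\varphi(\rho)-\Phi(\theta)\in H^1_0(\Omega)$ and $j=-\nabla\varphi(\rho)$.
\end{proposition}

\begin{proof}
Fix a nonnegative $\phi\in\mc C^1_c(0,T)$. For positive $f,f'$ and real $G$,
$$
N^2(f'-f)\log(f'/f)\ge2GN(f'-f)-\tfrac12G^2(f+f').
$$
Use this in \eqref{bal} with $G$ continuous, apply \eqref{Jlim}, and let $G$ tend to $\omega_{0,e_i}$ in $L^2(\bb M)$. Together with Lemma \ref{entropy} this gives
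\begin{equation}\label{micro}
-\int_0^T\phi'\,\mc P_t(\mc F)\,dt\le-\int\phi\,\big(\|\omega\|^2+j\cdot\nabla\theta\big)\,d\bb Q .
\end{equation}

For the second computation let $K>\sup|\theta|$, and let $\lambda^K$ be $\lambda$ truncated to $[-K,K]$. Define
$$
\mc F_{K,\ve}(\rho)=\max_v\int_\Omega\Big(\rho v-\pp(\theta+v)-\frac\ve2|\nabla v|^2\Big)du ,
$$
the maximum being over $v\in H^1_0(\Omega)$ with $|\theta+v|\le K$. For $\ve>0$ this is the conjugate of a strongly convex functional. It therefore has a Lipschitz gradient on $H^{-1}$, namely the maximizer $v_\ve$, and \eqref{liou} applies to it.

By Lemma \ref{fick}, $v_0=\lambda^K-\theta$ belongs to $H^1_0$ for almost every $(t,\rho)$, and $\nabla v_0\in L^2(\bb Q)$. It is the unique maximizer for $\ve=0$, because $\pp$ is strictly convex. Comparing the two maxima gives $\|\nabla v_\ve\|_{L^2}\le\|\nabla v_0\|_{L^2}$. Hence, as $\ve\to0$, $v_\ve\to v_0$ weakly in $H^1_0$ and $\mc F_{K,\ve}\to\mc F_{K,0}$. By dominated convergence,
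$$
-\int_0^T\phi'\,\mc P_t(\mc F_{K,0})\,dt=\int\phi\;j\cdot\nabla(\lambda^K-\theta)\,d\bb Q .
$$
The gradient of an $H^1$ function vanishes almost everywhere on each of its level sets. So \eqref{single} shows that $j\cdot\nabla\lambda^K=-\|\omega\|^2\one_{\{|\lambda|<K,\,\lambda\ne\lambda_c\}}$. As $K\to\infty$, $\mc F_{K,0}$ increases boundedly to $\mc F$, and we obtain
$$
-\int_0^T\phi'\,\mc P_t(\mc F)\,dt=-\int\phi\,\big(\|\omega\|^2\one_{\lambda\ne\lambda_c}+j\cdot\nabla\theta\big)\,d\bb Q .
$$
Comparison with \eqref{micro} shows that $\omega=0$, and hence $j=0$, almost everywhere on $\{\lambda=\lambda_c\}$.

Since $\sigma\le Cp(1-p)$, $\Phi(\lambda)$ is a Lipschitz function of $p(\lambda)$. The proposition follows from Lemma \ref{fick} and the chain rule.
\end{proof}

\section{Hydrodynamics and Hydrostatics}

In this section we deduce the two main results. Let $w$ be the harmonic function with boundary values $\Phi(\theta)$, and give $H^{-1}(\Omega)$ the norm $\|\cdot\|_{-1}$ dual to $\|\nabla\cdot\|_{L^2}$. Let $m_t$ be the mean of $\rho$ under $\mc P_t$. By \eqref{liou} for linear $\Psi$ and Proposition \ref{current},
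\begin{equation}\label{mean}
\partial_tm_t=\Delta\big(\mc P_t(\varphi(\rho))-w\big)\qquad\text{in }L^2([0,T],H^{-1}).
\end{equation}
Apply \eqref{liou} to $\Psi=\|\rho\|_{-1}^2$, and subtract the derivative of $\|m_t\|^2_{-1}$ given by \eqref{mean}. We get
\begin{equation}\label{contr}
\frac d{dt}\mc P_t\big(\|\rho-m_t\|_{-1}^2\big)=-\iint\!\!\int_\Omega\big(\varphi(\rho)-\varphi(\rho')\big)(\rho-\rho')\,du\,\mc P_t(d\rho)\,\mc P_t(d\rho').
\end{equation}
The right side is nonpositive, since $\varphi$ is nondecreasing.

\subsection{The hydrodynamic limit}

\begin{proof}[Proof of Theorem \ref{hydro}]
The law $\mc P_0$ is the Dirac mass at $\rho_0$, and $\mc P_t$ is continuous in $t$. By \eqref{contr}, every $\mc P_t$ is a Dirac mass. By \eqref{mean} and Proposition \ref{current}, $m$ is then a weak solution of \eqref{pde}. This proves existence, as every $\rho_0$ is a limit of empirical measures. Two weak solutions satisfy
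$$
\frac d{dt}\|\rho_t-\rho'_t\|_{-1}^2=-2\int_\Omega\big(\varphi(\rho_t)-\varphi(\rho_t')\big)(\rho_t-\rho'_t)\,du\le0 .
$$
So the solution is unique, and the whole sequence converges to it.
\end{proof}

\subsection{The stationary state}

\begin{proof}[Proof of Theorem \ref{static}]
Start the process from $\mu^N_{ss}$, so that $\mc P_t=\mc P$ does not depend on $t$. The left side of \eqref{contr} vanishes. Hence $\varphi(\rho)=\varphi(\rho')$ for $\mc P\otimes\mc P$-almost every pair, that is, $\varphi(\rho)$ is deterministic. By \eqref{mean} it equals $w$. As $\sigma>0$, the function $\Phi$ is injective, and so $\lambda_\zeta=\bar\lambda(u)$ almost everywhere.

The function $w-\Phi(\lambda_c)$ is analytic in $\Omega$ and not identically zero, so its zeros form a null set. Lemma \ref{LE} now gives $\mu_\zeta=\mu_{\bar\lambda(u)}$ almost everywhere. To obtain the first assertion, replace $g$ by its spatial average over $\Lambda_k$, let $N\to\infty$, and apply the ergodic theorem for $\mu_{\bar\lambda(u)}$ as $k\to\infty$.

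For the second assertion, detailed balance gives, with $b=\{x,y\}$,
$$
\mu^N_{ss}\big(c_b(\eta_x-\eta_y)\big)=-\tfrac12\,\mu^N\big(c_b(\eta_x-\eta_y)\nabla_bf\big),\qquad f=d\mu^N_{ss}/d\mu^N .
$$
By \eqref{Jlim}, the sum in the statement tends to $T^{-1}\int G\,j_i\,d\bb Q$. By Proposition \ref{current} this equals $-\int_\Omega G\,\partial_iw\,du$. Neither limit depends on the subsequence.
\end{proof}

\end{document}
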